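\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\let\ul\underline
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\fin}{\mathrm{fin}}

\title{Density of solutions for systems of forms with few linear subspaces}
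\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider $s$ forms of degrees at most $d$ over a number field. We prove that they satisfy the smooth Hasse principle and weak approximation whenever the variety of $m$-tuples spanning a linear space of solutions has the expected dimension, where $m$ is a power of $\log s$. In particular, if there is one smooth rational solution then the rational solutions are Zariski dense. The theorems of Birch, Schmidt and Lampert require a rank which is polynomially large in $s$, whereas our hypothesis allows the Birch rank to be polylogarithmic. The proof gives a Hardy--Littlewood asymptotic formula, by running the circle method for each degree on the variety cut out by the forms of lower degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and let $\ul f$ be a system of $s$ forms in $K[x_1,\ldots,x_n]$, of which $s_\ell$ have degree $\ell$ for $2\le \ell\le d$. (Linear forms can be removed by restricting to a subspace.) We ask when the $K$-points of the zero locus $Z(\ul f)$ are dense. Our answer is in terms of the linear spaces on $Z(\ul f)$ over the algebraic closure.

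\begin{definition}
Let $T_m(\ul f)$ be the list of coefficients of $\ul f(t_1u_1+\ldots+t_mu_m)$ as polynomials in $t_1,\ldots,t_m$, and let $Z_m(\ul f)\subset(\A^n)^m$ be their zero locus. We say that $\ul f$ is \emph{$m$-flat} if
\[
\codim Z_m(\ul f)=\sum_{\ell=2}^d s_\ell\binom{m+\ell-1}{\ell},
\]
that is, if $T_m(\ul f)$ is a regular sequence.
\end{definition}

A zero of $\ul f$ is \emph{smooth} if the Jacobian matrix has rank $s$ there.

\subsection{Density for systems of large rank}
The \emph{Birch rank} of $\ul f$ is the least codimension of the locus $\nabla f=0$, as $f$ runs over the nontrivial $\overline K$-linear combinations of forms of equal degree in $\ul f$. Bik, Draisma and Snowden \cite{BDS} showed that large Birch rank implies density over every Brauer field of characteristic zero, and Lampert \cite{Lam} made this effective.

\begin{theorem}[Lampert]\label{thm:Lam}
Over a totally imaginary number field or a $p$-adic field $K$, the zeros of $s$ forms of degree $d$ are Zariski dense if the Birch rank exceeds $C(d,K)s^{2^{d-1}}$.
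\end{theorem}

When smooth local zeros are given, the circle method needs less \cite{Birch,Skinner}.

\begin{theorem}[Birch, Skinner]
Suppose that the gradients of $s$ forms of degree $d$ over a number field are independent outside codimension greater than $(d-1)2^{d-1}s(s+1)$. Then their smooth zeros satisfy the Hasse principle and weak approximation.
\end{theorem}

Forms of differing degrees were treated in \cite{Schmidt,BHB,FM}. Rydin Myerson \cite{RM1,RM2,RM3} obtained a threshold linear in $s$ for quadratic, cubic and generic systems; see \cite{KY,DW} for recent progress in degrees two and three. Lampert, Snowden and Ziegler \cite{LSZ} proved density theorems in which the forms of each degree need only have large rank modulo those of lower degree.

Each of these results asks that \emph{every} combination of the forms of degree $\ell$ have rank at least proportional to $s_\ell$. This is far from necessary. For instance, $s$ nonsingular forms in disjoint sets of variables can be treated one at a time, however small their ranks are compared with $s$.

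\subsection{Density for flat systems}
Our main result replaces the rank hypothesis by a single dimension count.

\begin{theorem}\label{thm:main}
For every $d$ there is a constant $C_d$ with the following property. Suppose that $\ul f$ is $m$-flat for some
\[
m\ge \big(\log (3s[K:\Q])\big)^{C_d},
\]
and has a smooth zero over every completion of $K$. Then the smooth locus of the projective variety $\ul f=0$ has $K$-points and satisfies weak approximation. In particular, the $K$-points of $Z(\ul f)$ are Zariski dense.
\end{theorem}

This will follow from an asymptotic formula with a power saving, theorem \ref{thm:count} below. As in \cite{Lam}, density has a consequence for polynomial maps.

\begin{corollary}\label{cor:surj}
Let $g_1,\ldots,g_s\in K[x_1,\ldots,x_n]$ be polynomials whose leading forms satisfy the hypotheses of theorem \ref{thm:main}. Then $\ul g:K^n\to K^s$ is surjective.
\end{corollary}

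We stress that local solubility is a hypothesis here. Theorem \ref{thm:Lam} supplies it at the finite places when the rank is large, but we do not know whether flatness alone does. Thus we do not prove that a nearly linear number of variables forces an arbitrary system to have a zero. We also do not know whether $m$ can be taken independent of $s$. The constant $C_d$ is computable, and we have not tried to make it small.

\subsection{Examples}
Put $b=2\binom{m+d-1}{d}+1$, which is polylogarithmic in $s$ for the least $m$ allowed in theorem \ref{thm:main}. The following systems are $m$-flat.
\begin{itemize}
\item Systems of Birch rank greater than $2\sum_\ell s_\ell\binom{m+\ell-1}{\ell}+d'-1$, where $d'$ is the number of degrees that occur. This is \cite[Lemma 4.7]{Lam}.
\item Unions of $m$-flat systems in disjoint sets of variables.
\item Triangular systems $f_j=f_j(x^{(1)},\ldots,x^{(j)})$, $j\in[s]$, in blocks of variables $x^{(j)}$, such that each $h_j=f_j(0,\ldots,0,x^{(j)})$ has Birch rank at least $b$. The degrees may come in any order. Indeed, the fibers of $Z_m(f_1,\ldots,f_j)\to Z_m(f_1,\ldots,f_{j-1})$ are cut out by polynomials with leading forms $T_m(h_j)$.
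\item Sparse systems, in which $f_j$ is a general form in a prescribed set $V_j$ of variables and any $k$ of the sets $V_j$ cover at least $bk$ variables. By Hall's theorem such a system specializes to nonsingular forms in disjoint sets of $b$ variables, and flatness is an open condition.
\end{itemize}
In the last three cases the Birch rank can be as small as $b$. Unlike Birch rank, flatness is also unchanged if we add to a form any multiples of the forms of lower degree.

\subsection{Structure of the paper}
In section 2 we state the asymptotic formula, deduce the results above from it, and formulate three propositions. Section 3 derives the asymptotic formula from these propositions. Section 4 develops some inequalities for multilinear exponential sums, and sections 5--7 use them to prove the propositions.

\section{Proof of corollaries and statement of propositions}

\subsection{Proof of theorem \ref{thm:main} and corollary \ref{cor:surj}}
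Write $e(t)=\exp(2\pi i t)$, $\rho(x)=\exp(-\pi|x|^2)$ and $\T=\R/\Z$. For a system with integer coefficients, let $f_\ell:\Z^n\to\Z^{s_\ell}$ be the tuple of forms of degree $\ell$, and put
\[
X_\ell=\{x\in\Z^n:f_2(x)=\ldots=f_\ell(x)=0\},\qquad D_\ell=\sum_{i=2}^{\ell} is_i.
\]
Let $\tau_{1,\infty}$ and $\tau_{1,p}$ be the standard Haar measures on $\R^n$ and $\Z_p^n$. The local density measures are the weak limits
\[
\tau_{\ell,\infty}=\lim_{T\to\infty}T^{s_\ell}\rho(Tf_\ell)\,\tau_{\ell-1,\infty},\qquad
\tau_{\ell,p}=\lim_{k\to\infty}p^{ks_\ell}\one[f_\ell\equiv0\bmod p^k]\,\tau_{\ell-1,p}.
\]
Near a smooth zero the forms can be taken as local coordinates, so there the limits exist and equal the usual Leray measures. In particular, they give positive mass to every neighborhood of a smooth zero.

\begin{theorem}\label{thm:count}
Suppose that $\ul f$ has integer coefficients, is $m$-flat with $m\ge(\log 3s)^{C_d}$, and has a smooth zero over every completion of $\Q$. Then for $1\le\ell\le d$ the above limits exist, and $\tau_{\ell,\fin}=\prod_p\tau_{\ell,p}$ converges absolutely to a nonzero measure on $\widehat\Z^n$. There are $A,\delta>0$ such that for $P\ge1$,
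\begin{equation}\label{eq:count}
P^{D_\ell-n}\sum_{x\in X_\ell}w(x/P)g(x)=\tau_{\ell,\infty}(w)\,\tau_{\ell,\fin}(g)+O\big(q^A\|w\|_{C^A}P^{-\delta}\big).
\end{equation}
Here $w$ is any smooth function supported in a fixed ball, and $g$ is any function of $x\bmod q$ with $|g|\le1$.
\end{theorem}

We record two consequences of flatness.

\begin{claim}\label{cl:flat}
Let $\ul f$ be $m$-flat.
\begin{enumerate}
\item Any $t$ linearly independent homogeneous linear combinations of the forms $T_m(\ul f)$ cut out a variety of pure codimension $t$.
\item If $m\ge3$ then $Z(\ul f)$ is a geometrically irreducible complete intersection.
\end{enumerate}
\end{claim}

\begin{proof}
The combinations in (1) extend to a homogeneous basis of the span of $T_m(\ul f)$, which is again a regular sequence. In particular $Z=Z(\ul f)$ is a complete intersection. Over a zero $u_1$ which is not smooth, the fiber of $Z_m(\ul f)\to Z$ has dimension at least $m-1$ more than expected, because the equations $\nabla\ul f(u_1)\cdot u_i=0$ are dependent for each $i\ge2$. Such zeros therefore have codimension at least $m-1\ge2$ in $Z$. By Serre's criterion the cone $Z$ is normal, hence irreducible.
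\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Restriction of scalars gives $s[K:\Q]$ forms over $\Q$, which we scale to be integral. Over $\C$ they are equivalent to the union of the conjugates of $\ul f$ in disjoint sets of variables, so they are $m$-flat. Take smooth zeros $x_\infty$ and $x_p$ of this system, for finitely many $p$, with each $x_p$ scaled to be integral. Apply \eqref{eq:count} with $\ell=d$, with $w$ a bump function at $x_\infty$, and with $g$ the indicator of a small neighborhood of $(x_p)$. For large $P$ we get an integer zero $x$ which is close to each $x_p$ and has $x/P$ close to $x_\infty$. This proves weak approximation in projective space. Zariski density follows, since by claim \ref{cl:flat} every nonempty open set of smooth local points is Zariski dense.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:surj}]
Let $\ul f$ be the leading forms. Given $c\in K^s$, homogenize $\ul g-c$ with a new variable $y$ to get a system $\ul h$. Intersecting the cone $Z_m(\ul h)$ with $m$ hyperplanes gives $Z_m(\ul f)$, so $\ul h$ is $m$-flat. It has smooth local zeros with $y=0$, and $y$ does not vanish identically on $Z(\ul h)$ by a dimension count. Theorem \ref{thm:main} now gives a $K$-point with $y\ne0$.
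\end{proof}

\subsection{Three propositions}
From now on $\ul f$ has integer coefficients. The letters $c,C$, possibly with subscripts, denote positive constants depending only on $d$. Implied constants may depend on $\ul f$ and $\eps$.

Let $M(u_1,\ldots,u_\ell)\in\Z^{s_\ell}$ be the coefficient of $t_1\cdots t_\ell$ in $f_\ell(\sum t_iu_i)$. It is symmetric and multilinear, and equals the iterated difference $\Delta_{u_1}\cdots\Delta_{u_\ell}f_\ell$. For a set $F$ of indices with $2\le|F|\le d$ we write $u_F=(u_i)_{i\in F}$, $M_F=M(u_F)$ and $s_F=s_{|F|}$. Let
\[
Y^\ell_N=\{(u_1,\ldots,u_N): M_F=0\text{ whenever }2\le|F|<\ell\}.
\]
The following is a version of the relative geometric rank used in \cite{LSZ}.

\begin{definition}
For $a\in\A^{s_\ell}$, let $\Sigma_a$ be the set of $u\in Y^\ell_{\ell-1}$ for which there are vectors $\lambda_I$ with
\begin{equation}\label{eq:sigma}
a\cdot M(u_1,\ldots,u_{\ell-1},\cdot)=\sum_{\emptyset\ne I\subsetneq[\ell-1]}\lambda_I\cdot M(u_I,\cdot)
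\end{equation}
as linear forms. The \emph{relative rank} $r_\ell(a)$ is the codimension of $\Sigma_a$ in $Y^\ell_{\ell-1}$.
\end{definition}

A flat system may have combinations of small rank. The first proposition says that there are few of them.

\begin{proposition}[Few combinations have low rank]\label{prop:geo}
There is $C_0$ such that if $\mu\ge2$ and $\ul f$ is $m$-flat with $m\ge\mu^{C_0}$, then
\begin{equation}\label{eq:slope}
\dim\{a:r_\ell(a)\le r\}\le r/\mu\qquad\text{for all }r\ge0,\ 2\le\ell\le d.
\end{equation}
\end{proposition}

For the other two propositions, take $c_0$ sufficiently small, put
\begin{equation}\label{eq:param}
\eta=c_0/\log 3s,\qquad \mu=\eta^{-2},
\end{equation}
and assume that $\ul f$ is $m$-flat with $m\ge\mu^{C_0}$. This determines $C_d$. Define
\[
\Pi_\ell(\alpha;P)=\sum_{u_1,\ldots,u_\ell\in\Z^n}e(\alpha\cdot M_{[\ell]})\prod_{i=1}^\ell P^{-n}\rho(u_i/P)\prod_{\substack{F\subsetneq[\ell]\\|F|\ge2}}P^{|F|s_F}\one[M_F=0].
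\]
We will see that this is nonnegative. Let $\fM(H)\subset\T^{s_\ell}$ be the set of points $a/r+\beta/P^\ell$ with $a\in\Z^{s_\ell}$, $1\le r\le H$ and $|\beta|\le H$.

\begin{proposition}[Bounds for the multilinear sum]\label{prop:mean}
For $P\ge1$ we have
\[
P^{\ell s_\ell}\int_{\T^{s_\ell}}\Pi_\ell(\alpha;P)^\eta\,d\alpha\ll P^\eps.
\]
If $1\le H\le P^{1/(d+1)}$ and $\alpha\notin\fM(H)$, then $\Pi_\ell(\alpha;P)\ll P^\eps H^{-1/(2s+2)}$.
\end{proposition}

\begin{proposition}[Relative Weyl differencing]\label{prop:weyl}
There is $c_1$, independent of $c_0$, such that uniformly in $\alpha\in\T^{s_\ell}$ and $\xi\in\R^n$,
\[
P^{D_{\ell-1}-n}\sum_{x\in X_{\ell-1}}\rho(x/P)\,e(\alpha\cdot f_\ell(x)+\xi\cdot x)\ll P^\eps\,\Pi_\ell(\alpha;2P)^{c_1}.
\]
\end{proposition}

\subsection{Proof idea}
A combination of polylogarithmic rank saves only $P^{(\log s)^{O(1)}}$ in an exponential sum, so we can never afford to lose a factor $P^s$. This rules out a pointwise treatment of the minor arcs. It also forbids discarding the equations of lower degree when we apply Cauchy--Schwarz. We therefore keep those equations throughout, with their expected normalization, following the philosophy of relative rank in \cite{LZ}. Differencing creates auxiliary vectors and equations, and lemma \ref{lem:removal} removes them at the cost of a small \emph{power} of the sum being estimated.

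The mean value in proposition \ref{prop:mean} is bounded by induction on scales, dividing one side length by a prime $p$ at each step. This is in the spirit of Davenport's shrinking lemma \cite{Dav}. Two large values whose frequencies differ by $a/p$ force $a$ to have low rank modulo $p$, which is a form of Rydin Myerson's repulsion principle \cite{RM1}. Its proof adapts Lovett's argument for the subadditivity of analytic rank \cite{Lov}. About $\log s$ of the steps are costly, which accounts for the logarithm in our results. Proposition \ref{prop:geo} is proved by Taylor expansion at a generic point of $\Sigma_a$, an idea from \cite{CM,KLP}.

\section{Proof of theorem \ref{thm:count}}

We use induction on $\ell$. The case $\ell=1$ is Poisson summation. Assume the theorem for $\ell-1$, with $A>n$, and write $L=q^A\|w\|_{C^A}$. The left side of \eqref{eq:count} is $P^{\ell s_\ell}\int S(\alpha)\,d\alpha$, where
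\[
S(\alpha)=P^{D_{\ell-1}-n}\sum_{x\in X_{\ell-1}}w(x/P)g(x)e(\alpha\cdot f_\ell(x)).
\]
Expanding $w/\rho$ and $g$ in additive characters and applying proposition \ref{prop:weyl} gives $S(\alpha)\ll LP^\eps\Pi_\ell(\alpha;2P)^{c_1}$. We may assume that $\eta\le c_1/2$. By both parts of proposition \ref{prop:mean}, there is $\sigma>0$ such that
\begin{equation}\label{eq:minor}
P^{\ell s_\ell}\int_{\T^{s_\ell}\setminus\fM(H)}|S(\alpha)|\,d\alpha\ll LP^\eps H^{-\sigma}\qquad(1\le H\le P^{1/(d+1)}).
\end{equation}
For such $H$ and large $P$, the arcs around distinct rational points are disjoint. On them the inductive hypothesis gives
\begin{equation}\label{eq:major}
S(a/r+\beta/P^\ell)=I(\beta)G(a/r)+O(LH^{2A}P^{-\delta}),
\end{equation}
where $I(\beta)=\tau_{\ell-1,\infty}(w\,e(\beta\cdot f_\ell))$ and $G(a/r)=\tau_{\ell-1,\fin}(g\,e(a\cdot f_\ell/r))$. The normalized measure of $\fM(H)$ is $O(H^{2s+1})$.

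First fix a large $H$ and let $P$ be a sufficiently large fixed power of $H$. Comparing \eqref{eq:minor} and \eqref{eq:major} on $\fM(2H)\setminus\fM(H)$, and then summing dyadically, we get
\begin{equation}\label{eq:tail}
\sum_{a/r}\int_{\max(r,|\beta|)>H}|I(\beta)G(a/r)|\,d\beta\ll LH^{-\sigma/2},
\end{equation}
where $a/r$ runs over $(\Q/\Z)^{s_\ell}$ in lowest terms. Next fix $P$ and let $H$ be a sufficiently small fixed power of $P$. Then \eqref{eq:minor}--\eqref{eq:tail} give \eqref{eq:count} with a smaller $\delta$ and with main term $\sum_{a/r}\int I(\beta)G(a/r)\,d\beta$.

It remains to identify this term. Since $\tau_{\ell-1,\infty}$ and $\tau_{\ell-1,\fin}$ are nonzero, \eqref{eq:tail} shows that $\int I$ converges absolutely for every $w$, and that $\sum G$ converges absolutely for every $g$. Hence
\[
\int I(\beta)\,d\beta=\lim_{T\to\infty}\int I(\beta)\rho(\beta/T)\,d\beta=\tau_{\ell,\infty}(w).
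\]
Summing $G$ over the denominators dividing $p^k$ shows in the same way that $\tau_{\ell,p}$ exists. Taking $g=1$, we find
\[
\sum_p\left|\frac{\tau_{\ell,p}(1)}{\tau_{\ell-1,p}(1)}-1\right|\le\frac{1}{\tau_{\ell-1,\fin}(1)}\sum_{a/r}|G(a/r)|<\infty.
\]
Each $\tau_{\ell,p}(1)$ is positive because there is a smooth $p$-adic zero, so $\tau_{\ell,\fin}$ converges absolutely and is nonzero. Finally, if $g$ is the indicator of a residue class then $\sum G$ is an Euler product equal to $\tau_{\ell,\fin}(g)$. The same equality holds for all $g$ by linearity. \qed

\section{Some results on multilinear sums}

\subsection{Patterns}
A \emph{complex} is a finite set of vertices together with a family of subsets of sizes between $2$ and $d$, called faces, which is closed under passing to subsets of size at least $2$. We write $\K|J$ for the complex induced on a set $J$ of vertices, and $\partial J$ for the complex on $J$ whose faces are its proper subsets of size at least $2$. Each vertex $i$ carries a vector $u_i$. By claim \ref{cl:flat}, if there are at most $m$ vertices then the equations $M_F=0$ of the faces define a variety of the expected dimension.

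\begin{definition}
Fix a prime $p$. A \emph{pattern} is a complex with the following data.
\begin{itemize}
\item Each vertex is \emph{integral} or \emph{modular}. An integral vertex has a \emph{width} $P_i\gg1$, and $u_i\in\Z^n$ has weight $P_i^{-n}\rho(u_i/P_i)$. At a modular vertex, $u_i\in\F_p^n$ has weight $p^{-n}$.
\item Each face is \emph{exact} or \emph{modular}. An exact face has only integral vertices and exact subfaces, and its weight is $P_F^{s_F}\one[M_F=0]$, where $P_F=\prod_{i\in F}P_i$. A modular face has weight $p^{s_F}\one[M_F\equiv0\bmod p]$.
\end{itemize}
Let $\omega_\K(u)$ be the product of all the weights. A \emph{phase on $J$} is a multilinear function $\phi$ of $u_J$ with values in $\T$. We put $\Pi_\K(\phi)=\sum_u\omega_\K(u)e(\phi(u))$, and use the same notation for sums of phases.
\end{definition}

The weight of a face $F$ equals $\int_{G_F}e(\gamma\cdot M_F)\,d\gamma$. Here $G_F$ is $\T^{s_F}$ with Haar measure of total mass $P_F^{s_F}$ if $F$ is exact, and is $(p^{-1}\Z/\Z)^{s_F}$ with counting measure if $F$ is modular. A pattern is \emph{exact} if all its vertices are integral and all its faces are exact.

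The Fourier transform of a Gaussian is positive. Poisson summation on the real span of a subgroup $\Lambda\subset\Z^n$ therefore gives, for all $z,\xi\in\R^n$,
\begin{equation}\label{eq:poisson}
\Big|\sum_{u\in\Lambda}\rho((u-z)/P)e(\xi\cdot u)\Big|\le\sum_{u\in\Lambda}\rho(u/P)e(\xi\cdot u).
\end{equation}
Once the other vectors are fixed, the faces confine $u_i$ to a subgroup. So if $\phi$ is a phase on $J$ and $i\in J$, the sum of $\omega_\K e(\phi)$ over $u_i$ alone is nonnegative. We call this \emph{positivity}. It implies that $0\le\Pi_\K(\phi)\le\Pi_\K(0)$, and that
\begin{equation}\label{eq:pos}
|\Pi_\K(\phi+\psi)|\le\Pi_\K(\phi)\quad\text{if $\psi$ is independent of $u_i$ for some $i\in J$.}
\end{equation}
If $|J|\ge2$ and $\K'$ is obtained by increasing widths by bounded factors, it also gives $\Pi_\K(\phi)\ll\Pi_{\K'}(\phi)$: before changing a width, sum over a different vertex of $J$.

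\subsection{Removing, gluing and splitting}
We consider families of patterns with boundedly many vertices, depending on a large parameter $R$. We write $X\lesssim Y$ if $X\ll R^\eps Y$ for all $\eps>0$, uniformly in the family. Given $\eta>0$, call a face $F$ \emph{good} if
\[
\int_{G_F}\Pi_{\partial F}(\gamma\cdot M_F)^\eta\,d\gamma\lesssim1,
\]
where $\partial F$ inherits its data from the pattern.

\begin{lemma}[Removing]\label{lem:removal}
Suppose that $\K$ has $N\le1/(4\eta)$ faces, all of them good. Then $\Pi_\K(0)\lesssim1$. If $\phi$ is a phase on a set $J$ contained in no face, then
\[
\Pi_\K(\phi)\lesssim\Pi_{\K|J}(\phi)^{1-2\eta N}\lesssim\Pi_{\K|J}(\phi)^{1/2}.
\]
\end{lemma}

\begin{proof}
We use induction on $N$, the case $N=0$ being clear. For a maximal face $F$, the inductive hypothesis gives $\Pi_{\K-F}(\gamma\cdot M_F)\lesssim\Pi_{\partial F}(\gamma\cdot M_F)^{1/2}\lesssim1$. Hence
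\begin{equation}\label{eq:oneface}
\int_{G_F}\Pi_{\K-F}(\gamma\cdot M_F)^{2\eta}\,d\gamma\lesssim1,
\end{equation}
and $\Pi_\K(0)=\int\Pi_{\K-F}(\gamma\cdot M_F)\,d\gamma\lesssim1$. The second assertion follows at once if all faces lie in $J$. Otherwise choose $F\not\subset J$. Neither of $F,J$ contains the other, so \eqref{eq:pos} bounds $|\Pi_{\K-F}(\phi+\gamma\cdot M_F)|$ both by $\Pi_{\K-F}(\phi)$ and by $\Pi_{\K-F}(\gamma\cdot M_F)$. Integrating over $\gamma$ and using \eqref{eq:oneface}, we get $\Pi_\K(\phi)\lesssim\Pi_{\K-F}(\phi)^{1-2\eta}$. Now apply the inductive hypothesis.
\end{proof}

For a set $U$ of vertices, let $\Pi_\K(u_U;\phi)$ denote the sum with $u_U$ held fixed and the weights belonging to $\K|U$ omitted.

\begin{lemma}[Gluing]\label{lem:glue}
Let $\K$ be an exact pattern on $[\ell]$, let $U=[j]$ with $0\le j<\ell$, and let $J=[\ell]\setminus U$. Form an exact pattern $\widetilde\K$ as follows. For each $i\in J$, add a vertex $i^*$ of width $\sqrt2P_i$, change the width of $i$ to $P_i/\sqrt2$, and add the face $(F\setminus\{i\})\cup\{i^*\}$ for every face $F$ with $\max F=i$. Then for any phases $\phi,\phi'$ on $J$,
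\[
\Pi_\K(u_U;\phi)\,\Pi_\K(u_U;\phi')\ll\Pi_{\widetilde\K}(u_U;\phi-\phi').
\]
\end{lemma}

\begin{proof}
The left side is a sum over $u_J,u'_J$ with phase $\phi(u_J)-\phi'(u'_J)$. We identify $u_i'$ with $u_i$ for each $i\in J$ in increasing order. With all other vectors fixed, $u_i$ and $u_i'$ range over subgroups $\Lambda$ and $\Lambda'$, and the phase is $\xi\cdot u_i+\xi'\cdot u_i'$. The faces with maximum $i$ impose the same equations on both vectors, so $u_{i^*}=u_i'-u_i$ satisfies them too. For fixed $u_{i^*}$, the set of possible $u_i$ is empty or a coset of $\Lambda\cap\Lambda'$, and
\begin{equation}\label{eq:gauss}
\rho(u_i/P_i)\rho(u_i'/P_i)=\rho\big(u_{i^*}/(\sqrt2P_i)\big)\,\rho\big(\sqrt2(u_i+u_{i^*}/2)/P_i\big).
\end{equation}
By \eqref{eq:poisson}, the sum over this coset is at most, in absolute value, the centered sum over $\Lambda\cap\Lambda'$ with phase $(\xi+\xi')\cdot u_i$. This is the sum obtained by setting $u_i'=u_i$. At the end each face not contained in $U$ occurs once in its original form and once with its last vertex starred, so the normalizing factors agree up to constants.
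\end{proof}

\begin{lemma}[Splitting]\label{lem:split}
Let $i$ be an integral vertex of $\K$ with $P_i\gg p$. Form $\K^i$ by adding a modular vertex $\bar\imath$ and a modular face $(F\setminus\{i\})\cup\{\bar\imath\}$ for each face $F\ni i$, deleting the modular faces that contain $i$, and dividing $P_i$ by $p$. Let $\phi$ be a phase on a set containing $i$, and suppose that $\psi$ depends on $u_i$ only modulo $p$. Then
\[
|\Pi_\K(\phi+\psi)|\le\Pi_{\K^i}(p\phi).
\]
\end{lemma}

\begin{proof}
Fix the other vectors, and let $\Lambda$ be the subgroup to which the exact faces confine $u_i$. The residue $u_{\bar\imath}$ of $u_i$ satisfies the equations of all faces containing $i$ modulo $p$. Since $\Lambda\cap p\Z^n=p\Lambda$, the set of $u_i$ with a given residue is empty or a coset of $p\Lambda$, and $\psi$ is constant on it. By \eqref{eq:poisson}, the sum over this coset is bounded by $\sum_{u_i\in\Lambda}\rho(pu_i/P_i)e(p\phi)$. The normalizing factors of $\K$ and $\K^i$ have the same product.
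\end{proof}

\subsection{Sums over finite fields}
For $a\in\F_p^{s_\ell}$, let $\overline\Pi_\ell(a)$ be $\Pi_{\partial[\ell]}(a\cdot M_{[\ell]}/p)$ with all vertices modular.

\begin{lemma}\label{lem:ff}
Suppose that $\ul f$ is $(\ell+1)$-flat and that \eqref{eq:slope} holds in degree $\ell$. Then, uniformly in $p$,
\[
\sum_{a}\overline\Pi_\ell(a)^{2/\mu}\ll1,\qquad\text{and}\qquad\overline\Pi_\ell(a)\ll p^{-1/2}\quad(a\ne0).
\]
\end{lemma}

\begin{proof}
The sets $\{a:r_\ell(a)\le r\}$ are constructible over $\Q$, so we may assume that $p$ is large enough for \eqref{eq:slope} to hold over $\overline\F_p$. Let $Y=Y^\ell_{\ell-1}$. Summing over $u_\ell$ gives
\[
\overline\Pi_\ell(a)=p^{-\dim Y}\sum_{u\in\Sigma_a(\F_p)}p^{\kappa(u)},
\]
where $\kappa(u)$ is the dimension of the space of linear relations among the equations imposed on $u_\ell$. Now $p^{-\dim Y}\sum_{u\in Y(\F_p)}p^{2\kappa(u)}$ is the normalized number of points for the complex in which the vertex $\ell$ is duplicated. That variety has the expected dimension, so this quantity is $O(1)$. Cauchy--Schwarz gives $\overline\Pi_\ell(a)\ll p^{-r_\ell(a)/2}$. There are $O(p^{r/\mu})$ vectors of rank $r$, which proves the first bound. The vectors of rank zero form a cone of dimension zero, which proves the second.
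\end{proof}

\section{Proof of proposition \ref{prop:geo}}

We use induction on $\ell$, enlarging $C_0$ at each step. Write $k=\ell-1$ and $Y_N=Y_N^\ell$. Put $N=\lceil C_1\mu\rceil$ and $\mu'=C_2N^k$, with $C_1,C_2$ sufficiently large. We may assume that $m\ge2(k+N)$, and that \eqref{eq:slope} holds with $\mu'$ in place of $\mu$ in all degrees below $\ell$. Statements about dimension hold over all algebraically closed fields of characteristic zero simultaneously.

We first show that a top coefficient in a linear relation among the forms $M(u_F,\cdot)$ cannot vary much.

\begin{lemma}\label{lem:relation}
Let $Z\subset Y_{k+N}$ be irreducible of codimension $t$. Suppose that
\[
\sum_{F'}b_{F'}\cdot M(u_{F'},\cdot)=0
\]
on $Z$, where the $b_{F'}$ are vectors of rational functions and $F'$ runs over the nonempty subsets of size at most $j\le k-1$ of some set of $2k$ vertices. If $|F|=j$, then the image of $b_F$ has dimension at most $16t/\mu'$.
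\end{lemma}

\begin{proof}
Call the $2k$ vertices $1,\ldots,2k$. For a vector $b$, let $E_b$ be the set of $u\in Y_{2k}$ admitting such a relation with $b_F=b$. We claim that
\begin{equation}\label{eq:Eb}
\dim\{b:\codim E_b\le t'\}\le4t'/\mu'\qquad(t'\ge0).
\end{equation}
To the complex of $Y_{2k}$ add a vertex $*$ and the faces $F'\cup\{*\}$ for all $F'\ne F$ as above, and make everything modular. For the resulting pattern $\K$ and the phase $\phi_b=b\cdot M_{F\cup\{*\}}/p$, summing over $u_*$ gives
\[
\Pi_\K(\phi_b)\ge p^{-\dim Y_{2k}}\#E_b(\F_p).
\]
By lemma \ref{lem:ff}, we may apply lemma \ref{lem:removal} with $R=p$ and $\eta=2/\mu'$. It gives $\Pi_\K(\phi_b)\lesssim\overline\Pi_{j+1}(b)^{1/2}$, and hence $\sum_b\Pi_\K(\phi_b)^{4/\mu'}\lesssim1$.

Let $h$ be the left side of \eqref{eq:Eb}. Over some number field there is a geometrically irreducible variety of pairs $(b,u)$ with $u\in E_b$, whose projection to $b$ has $h$-dimensional image and nonempty fibers of constant dimension at least $\dim Y_{2k}-t'$. At large completely split primes, the Lang--Weil estimate \cite{LW} then shows that the last sum is $\gg p^{h-4t'/\mu'}$. This proves \eqref{eq:Eb}.

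Next, if $Z'\subset Y_{k+N}$ is irreducible, then its projection $\pi Z'\subset Y_{2k}$ has codimension at most $2\codim Z'$. Indeed, $Y_{k+N}\times_{Y_{2k}}Y_{k+N}$ is the variety of a complex with at most $m$ vertices, so
\[
2\dim Z'-\dim\pi Z'\le\dim(Z'\times_{Y_{2k}}Z')\le2\dim Y_{k+N}-\dim Y_{2k}.
\]
If the image of $b_F$ has dimension $h'$, apply this to a component of a general fiber of $b_F$. We get $\codim E_b\le2(t+h')$ for general $b$ in the image. By \eqref{eq:Eb}, $h'\le8(t+h')/\mu'$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:geo}]
Let $a$ be the generic point of an irreducible $h$-dimensional subvariety of $\{r_\ell\le r\}$, and let $\Omega$ be an algebraic closure of $\C(a)$. We work over $\Omega$. Our aim is to find a subvariety of $Y_{k+N}$ of codimension at most $CrN^k$ on which $h\binom N\ell$ further equations hold.

\emph{Step 1: Taylor expansion.}
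Choose a component $\Sigma$ of the closure of $\Sigma_a$ of codimension at most $r$ in $Y_k$. Let $u$ be its generic point and $L=\Omega(\Sigma)$ its function field, so that \eqref{eq:sigma} holds with vectors $\lambda_I$ over $L$. The tangent scheme of $Y_k$ is defined by independent linear combinations of the equations of $Y_{2k}$, so it has dimension $2\dim Y_k$. Thus $\dim T_uY_k\le\dim Y_k+r$, and the maximal ideal of the local ring of $Y_k$ along $\Sigma$ has at most $2r$ generators $z_i$. Lift the $z_i$ and $\lambda_I$ to rational functions on $(\A^n)^k$ which are regular at $u$.

Consider the tuples $v=(v_1,\ldots,v_N)$ with $(u,v)\in Y_{k+N}$. Introduce variables $\epsilon_1,\ldots,\epsilon_k$ with $\epsilon_j^3=0$. For each injection $\sigma:[k]\to[N]$, the point
\[
u^\sigma=(u_1+\epsilon_1v_{\sigma(1)},\ldots,u_k+\epsilon_kv_{\sigma(k)})
\]
lies on $Y_k$. Impose $z_i(u^\sigma)=0$ for all $i$ and $\sigma$. This amounts to at most $2r3^kN^k$ homogeneous equations of positive degree in $v$ over $L$. Let $\cC$ be an irreducible component of the resulting cone, and let $t(\cC)$ be the codimension of its closure in $Y_{k+N}$. By Krull's theorem,
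\[
t(\cC)\le r+2r3^kN^k.
\]
On $\cC$ the points $u^\sigma$ lie on $\Sigma$, so \eqref{eq:sigma} holds at $u^\sigma$.

Write $\lambda_I(u^\sigma)=\sum_\nu\lambda^\sigma_{I,\nu}\epsilon^\nu$, and identify subsets of $[k]$ with their indicator vectors. If $\nu\in\{0,1,2\}^k$ has an entry equal to $2$, the coefficient of $\epsilon^\nu$ in \eqref{eq:sigma} reads
\begin{equation}\label{eq:rel1}
\sum_I\sum_{S\subset I}\lambda^\sigma_{I,\nu-S}\cdot M(u_{I\setminus S},v_{\sigma(S)},\cdot)=0,
\end{equation}
where coefficients with a negative index are zero.

\emph{Step 2: making the relations trivial.}
We shrink $\cC$ until all coefficients in all the relations \eqref{eq:rel1} vanish, treating them in decreasing order of $|I|$. When the turn of a coefficient $b$ comes, lemma \ref{lem:relation} bounds the dimension of its image by $16t(\cC)/\mu'$. Since $b$ is homogeneous of positive degree in $v$, the closure of its image over $L$ is a cone of at most this dimension. So at most $16t(\cC)/\mu'$ linear forms in $b$ force $b=0$. Impose them and pass to a component. This is again a cone over $L$, and $t(\cC)$ grows by a factor of at most $1+16/\mu'$.

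If $S\subsetneq I$ and $j\in I\setminus S$, then $\lambda^\sigma_{I,[k]\setminus S}$ occurs in \eqref{eq:rel1} for $\nu=([k]\setminus S)+\{j\}$, so it now vanishes. The coefficient of $\epsilon_1\cdots\epsilon_k$ in \eqref{eq:sigma} therefore reads
\begin{equation}\label{eq:rel2}
a\cdot M(v_{\sigma([k])},\cdot)=\sum_I\lambda^\sigma_{I,[k]\setminus I}\cdot M(v_{\sigma(I)},\cdot).
\end{equation}
Two injections with the same image give two expressions for the same linear form. Their difference is another relation, and we shrink $\cC$ in the same way until all such differences have zero coefficients. Altogether we have treated at most $CN^k$ coefficients. If $C_2$ is large, $t(\cC)$ has at most doubled, so $t(\cC)\le CrN^k$.

The coefficient $\lambda^\sigma_{I,[k]\setminus I}$ now depends only on the two sets $\sigma(I)$ and $T=\sigma([k]\setminus I)$. By its definition it does not depend on the restriction of $\sigma$ to $I$. Hence it depends only on $T$, and we call it $\Lambda_T$. For $F\subset[N]$ with $|F|=\ell$ and $i\in F$, equation \eqref{eq:rel2} becomes
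\begin{equation}\label{eq:crit}
a\cdot M(v_{F\setminus\{i\}},\cdot)=\sum_{\substack{T\subset F\setminus\{i\}\\1\le|T|\le\ell-2}}\Lambda_T\cdot M(v_{F\setminus(T\cup\{i\})},\cdot).
\end{equation}

\emph{Step 3: differentiating in $a$.}
Evaluating \eqref{eq:crit} at $v_i$ gives $a\cdot M(v_F)=0$ on $\cC$. Let $\partial$ be a derivation of $\Omega$ over $\C$, extended to the function field of $\cC$. Evaluating \eqref{eq:crit} at $\partial v_i$ and summing over $i\in F$, we obtain
\[
a\cdot\partial\big(M(v_F)\big)=\sum_{\substack{T\subset F\\1\le|T|\le\ell-2}}\Lambda_T\cdot\partial\big(M(v_{F\setminus T})\big)=0.
\]
Consequently $(\partial a)\cdot M(v_F)=0$ on $\cC$. The vectors $\partial a$ span a space of dimension $h$ over $\Omega$, so claim \ref{cl:flat} gives
\[
h\binom N\ell\le t(\cC)\le CrN^{\ell-1}.
\]
Here $C$ is independent of $C_1$, and so $h\le r/\mu$ if $C_1$ is large.
\end{proof}

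\section{Proof of proposition \ref{prop:mean}}

From now on $\eta$ and $\mu$ are as in \eqref{eq:param}, so lemma \ref{lem:ff} applies in every degree. Call a pattern \emph{$\ell$-admissible} if $p\le R$ and all its widths satisfy $R^\ell\ll P_i\ll R^{d+1}$. Every pattern below has at most $C$ faces. The condition $N\le1/(4\eta)$ of lemma \ref{lem:removal} therefore holds when $c_0$ is small.

\begin{lemma}\label{lem:good}
For $\ell\le d$, every face of size at most $\ell$ in an $\ell$-admissible pattern is good.
\end{lemma}

\begin{proof}
We use induction on $\ell$, the case $\ell=1$ being empty. Let $J$ be a face of size $\ell$. Gluing or splitting an $\ell$-admissible pattern on $\partial J$ produces an $(\ell-1)$-admissible pattern with faces of size less than $\ell$. By the inductive hypothesis, lemma \ref{lem:removal} applies to all such patterns.

\emph{Step 1: modular faces.}
We claim that every $\ell$-admissible pattern $\K$ on $\partial J$ satisfies
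\begin{equation}\label{eq:modp}
\Pi_\K(a\cdot M_J/p)\lesssim\overline\Pi_\ell(a)^{c_2},\qquad c_2=2^{-2^d}.
\end{equation}
Write $\phi=a\cdot M_J/p$. Let $I$ be a maximal exact face, and let $\K_1$ be obtained by making it modular. Then
\[
\Pi_\K(\phi)=(P_I/p)^{s_I}\int_{[0,1]^{s_I}}\Pi_{\K_1}(\phi+\gamma\cdot M_I/p)\,d\gamma.
\]
By \eqref{eq:pos}, the integrand is bounded by $\Pi_{\K_1}(\phi)$. For a second bound, split $\K_1$ at a vertex $i\in I$. Lemmas \ref{lem:split} and \ref{lem:removal} bound the integrand by
\[
\Pi_{\K_1^i}(\gamma\cdot M_I)\lesssim\Pi_{\partial I}(\gamma\cdot M_I)^{1/2},
\]
where $\partial I$ is exact and $i$ has width $P_i/p$. Take the geometric mean of the two bounds and apply the inductive hypothesis to $I$. This gives $\Pi_\K(\phi)\lesssim\Pi_{\K_1}(\phi)^{1/2}$.

After at most $2^d$ such steps all faces are modular. An integral vertex gives weight $O(p^{-n})$ to each residue class, so by positivity we can make the vertices modular one at a time at a bounded cost. This proves \eqref{eq:modp}. Since $c_2\eta\ge2/\mu$, lemma \ref{lem:ff} shows that $J$ is good if it is modular.

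\emph{Step 2: changing one width.}
Now let $J$ be exact. Put $\Pi(\alpha)=\Pi_{\partial J}(\alpha\cdot M_J)$, and let $V(Q)$ be the measure in $G_J$ of the set where $\Pi\ge1/Q$. Define $\Pi'$ and $V'$ in the same way with one width $P_i$ divided by $p$. By lemmas \ref{lem:split} and \ref{lem:removal},
\begin{equation}\label{eq:shrink1}
\Pi(\alpha)\le\Pi_{(\partial J)^i}(p\alpha\cdot M_J)\lesssim\Pi'(p\alpha)^{1-C\eta}.
\end{equation}
In the middle expression, the sum over $u_{\bar\imath}$ equals $p^\kappa$ for an integer $\kappa\ge0$ which is independent of $u_i$. Use positivity and the inequality $p^\kappa\le1+p^{2\kappa-1}$. The factor $p^{2\kappa}$ is the sum over two copies of $\bar\imath$, so lemma \ref{lem:removal} also gives
\begin{equation}\label{eq:shrink2}
\Pi(\alpha)\le\Pi'(p\alpha)+O(R^\eps/p).
\end{equation}
Finally, lemmas \ref{lem:glue} and \ref{lem:removal} together with \eqref{eq:modp} give
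\begin{equation}\label{eq:repulsion}
\Pi(\alpha+a/p)\,\Pi(\alpha)\lesssim\overline\Pi_\ell(a)^{c_2/2}.
\end{equation}

Suppose that $p\ge R/2$, that $Q$ is at least a fixed positive power of $R$, and that $R$ is large. By \eqref{eq:repulsion} and lemma \ref{lem:ff}, each fiber of $\alpha\mapsto p\alpha$ contains at most $Q^{C/\mu}$ points with $\Pi\ge1/Q$. It contains at most one such point if $Q^C\le R$. Multiplication by $p$ has degree $p^{s_\ell}$, which is exactly the ratio of the total masses used in $V$ and $V'$. Therefore, for a suitable $C_3$,
\begin{align}
V(Q)&\le Q^{C_3/\mu}\,V'(Q^{1+C_3\eta}),\label{eq:costly}\\
V(Q)&\le V'(2Q)\qquad\text{if }Q^{C_3}\le R.\label{eq:free}
\end{align}

\emph{Step 3: induction on scales.}
Fix $\delta>0$ and let $Q\ge R^\delta$. We claim that $V(Q)\le Q^{\eta/2}$ for large $R$. Repeat the following operation: write the largest current width as $R_*^{d+1}$, and divide it by a prime in $[R_*/2,R_*]$. Stop as soon as $P_J^{s}\le Q^{\eta/4}$.

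Before each operation the pattern is $\ell$-admissible for the parameter $R_*$, and $R_*$ is at least a fixed positive power of $R$. Each operation multiplies $\log P_J$ by at most $1-c$, so the number of operations is bounded independently of $R$. Use \eqref{eq:free}, with parameter $R_*$, for as long as it applies. This changes $Q$ by a bounded factor and leaves $P_J\le Q^C$. At most $T=C\log(3s/\eta)$ operations remain, and for these we use \eqref{eq:costly}. Since
\[
\eta\log(3s/\eta)=c_0+\eta\log(1/\eta),
\]
we may assume that $C_3\eta T\le1/8$. The level then stays below $Q^2$. Bounding the final measure by its total mass, we get
\[
V(Q)\le Q^{2C_3T/\mu}\,Q^{\eta/4}\le Q^{\eta/2},
\]
as claimed.

Now consider $\int_{G_J}\Pi^\eta$. Since $\Pi\lesssim1$, the set where $\Pi\ge R^{-\delta}$ contributes $\lesssim R^\delta$. The rest contributes $O(1)$ by dyadic summation. As $\delta$ is arbitrary, $J$ is good.
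\end{proof}

\begin{proof}[Proof of proposition \ref{prop:mean}]
The mean value estimate is lemma \ref{lem:good} with $R=P^{1/(d+1)}$. For the pointwise estimate put $\theta=1/(2s+2)$, and suppose that $\Pi_\ell(\alpha;P)\ge P^\eps H^{-\theta}$ with $P$ large. We must show that $\alpha\in\fM(H)$. Since $\Pi_\ell\lesssim1$, the number $H$ is at least a fixed positive power of $P$.

Let $\Pi'$ be the sum with widths $2P/H,P,\ldots,P$. By \eqref{eq:shrink2} and positivity, $\Pi'(p\alpha)\gg P^\eps H^{-\theta}$ for every prime $p\in[H/2,H]$. Since $|M_{[\ell]}|\ll\prod|u_i|$ and $|u|\rho(u)\ll\rho(u/2)$, lemma \ref{lem:removal} gives $|\nabla\Pi'|\lesssim P^\ell/H$. Thus $\Pi'\ge H^{-\theta}$ on the ball of radius $H^{1-\theta}P^{-\ell}$ around each $p\alpha$. If these balls were disjoint, we would have
\[
(P^\ell/H)^{s_\ell}\int_{\T^{s_\ell}}(\Pi')^\eta\gg\frac{H}{\log H}\,H^{-\theta(s+1)}=\frac{H^{1/2}}{\log H},
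\]
contrary to lemma \ref{lem:good}. So for two distinct primes $p,p'$, the point $(p-p')\alpha$ lies within $HP^{-\ell}$ of an integer vector. Hence $\alpha\in\fM(H)$.
\end{proof}

\section{Proof of proposition \ref{prop:weyl}}

We prove a bound for every sum that arises during differencing, starting with the linear ones. Take $R=P^{1/(d+1)}$ and $B_j=2^{-j/2}P$. Give the vertices of $[\ell]$ the widths $P_j=\sqrt2B_{j-1}$ for $j<\ell$, and $P_\ell=B_{\ell-1}$. All patterns in this section are exact with widths comparable to $P$, so their faces are good by lemma \ref{lem:good}.

\begin{definition}
A \emph{stage} is a pair $(j,\K)$, where $0\le j<\ell$ and $\K$ is a subcomplex of $\partial[\ell]$ which includes every face not containing $J=\{j+1,\ldots,\ell\}$. Its \emph{equations} are the pairs $(I,b)$ with $I\subset[j]$ and $1\le b\le\ell-j$ such that $I\cup\{\ell-b+1,\ldots,\ell\}$ is a face of $\K$. For $u=(u_1,\ldots,u_j)$ and a real symmetric $(\ell-j)$-linear form $\psi$, put
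\[
S(u;\psi)=\sup\Big|\sum_{x\in\Z^n}B_j^{-n}\rho\Big(\frac{x-z}{B_j}\Big)e(h(x))\prod_{(I,b)}P^{(|I|+b)s_{|I|+b}}\one[g_{I,b}(x)=0]\Big|.
\]
The supremum is over $z\in\R^n$, real polynomials $h$ whose $(\ell-j)$-th difference is $\psi$, and integer polynomial maps $g_{I,b}$ whose $b$-th difference is $M(u_I,\cdot,\ldots,\cdot)$.
\end{definition}

Let $\omega_j(u)$ be the weight of the complex of all faces contained in $[j]$. Call a nonnegative function $W(u)$ \emph{tame} if, for each $r\ge1$, its norm in $L^r(\omega_j)$ is $\lesssim1$ provided that $c_0$ is small in terms of $d$ and $r$. Products and fixed positive powers of tame functions are tame. The function $\Pi_{\mathcal L}(u;0)$ is tame for every pattern $\mathcal L$ occurring below. Indeed, its $r$-th moment is the total weight of $r$ copies of $\mathcal L$ joined along $[j]$, and lemma \ref{lem:removal} applies.

\begin{lemma}\label{lem:stages}
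For each stage $(j,\K)$ there are a constant $0<c\le1/2$, independent of $c_0$, and a tame function $W$ such that
\[
S(u;\psi)\le W(u)\,\Pi_\K(u;\psi)^c\qquad\text{for all }u,\psi.
\]
\end{lemma}

\begin{proof}
Suppose first that $j=\ell-1$ and that no face contains $\ell$. There are no equations and $h$ is linear, so \eqref{eq:poisson} gives $S(u;\psi)\le\Pi_\K(u;\psi)\ll\Pi_\K(u;\psi)^{1/2}$. Every other stage is reached from this one by the following two moves. In each we assume the lemma for $(j,\K)$, and write $S'$ for the sum at the new stage.

\emph{Adding a face.}
Let $\K'$ be obtained by adding a face $F\supset J$. Write $\Pi=\Pi_\K$, and suppress $u$ from the notation. Detecting the new equation by orthogonality gives
\[
S'(\psi)\ll\int_{G_F}S(\psi+\gamma\cdot M_F)\,d\gamma\le W\int_{G_F}\Pi(\psi+\gamma\cdot M_F)^c\,d\gamma.
\]
Since $\int\Pi(\psi+\gamma\cdot M_F)\,d\gamma=\Pi_{\K'}(\psi)$, H\"older's inequality yields
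\[
S'(\psi)\ll WE^{1-c/2}\,\Pi_{\K'}(\psi)^{c/2},\qquad E=\sup_\psi\int_{G_F}\Pi(\psi+\gamma\cdot M_F)^{c'}\,d\gamma,
\]
where $c'=c/(2-c)$. It remains to show that $E$ is tame.

For given $u$ and $\psi$, let $\gamma_0$ maximize the integrand. Put $\widetilde\Pi(u;\gamma)=\Pi_{\widetilde\K}(u;\gamma\cdot M_F)$. By lemma \ref{lem:glue},
\[
\Pi(\psi+\gamma\cdot M_F)^2\le\Pi(\psi+\gamma\cdot M_F)\,\Pi(\psi+\gamma_0\cdot M_F)\ll\widetilde\Pi(u;\gamma-\gamma_0).
\]
Therefore $E(u)\ll\int\widetilde\Pi(u;\gamma)^{c'/2}\,d\gamma$. For $r\ge2/c'$, Cauchy--Schwarz and lemma \ref{lem:removal} give
\begin{align*}
\sum_u\omega_j\widetilde\Pi(u;\gamma)^{rc'/2}&\le\Big(\sum_u\omega_j\widetilde\Pi(u;\gamma)\Big)^{1/2}\Big(\sum_u\omega_j\widetilde\Pi(u;0)^{rc'-1}\Big)^{1/2}\\
&\lesssim\Pi_{\partial F}(\gamma\cdot M_F)^{1/4}.
\end{align*}
By Minkowski's inequality and lemma \ref{lem:good},
\[
\|E\|_r\lesssim\int_{G_F}\Pi_{\partial F}(\gamma\cdot M_F)^{1/(4r)}\,d\gamma\lesssim1
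\]
once $\eta\le1/(4r)$. So $E$ is tame.

\emph{Lowering $j$.}
Suppose that $j\ge1$ and that $\K$ consists exactly of the faces not containing $\{j,\ldots,\ell\}$. We pass to the stage $(j-1,\K)$. Square a sum defining $S'(u_{[j-1]};\psi)$, and write its two variables as $x$ and $x+u_j$. The two copies of an equation $(I,b)$ become
\[
g_{I,b}(x)=0,\qquad\Delta_{u_j}g_{I,b}(x)=0.
\]
The second of these has type $(I\cup\{j\},b-1)$ if $b\ge2$, and is the face equation $M_{I\cup\{j\}}=0$ if $b=1$. We obtain precisely the equations of the stage $(j,\K)$ and the faces in $[j]$ containing $j$, each with its normalizing factor up to a constant. Let $\omega'$ be the product of the weights of $j$ and of these faces, so that $\omega_j=\omega_{j-1}\omega'$. By \eqref{eq:gauss} and H\"older's inequality,
\begin{align*}
S'(u_{[j-1]};\psi)^2&\ll\sum_{u_j}\omega'\,S(u;\psi(u_j,\cdot))\le\sum_{u_j}\omega'\,W(u)\,\Pi_\K(u;\psi(u_j,\cdot))^c\\
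&\le\Pi_\K(u_{[j-1]};\psi)^c\Big(\sum_{u_j}\omega'\,W_1\Big)^{1-c},
\end{align*}
where $W_1=W^{1/(1-c)}$ is tame. To see that $\sum_{u_j}\omega'W_1$ is tame, put $W_0=\sum_{u_j}\omega'$, which is a tame function of $u_{[j-1]}$. Then
\[
\sum_{u_{[j-1]}}\omega_{j-1}\Big(\sum_{u_j}\omega'W_1\Big)^r\le\sum_u\omega_jW_0^{r-1}W_1^r\le\Big(\sum_{u_{[j-1]}}\omega_{j-1}W_0^{2r-1}\Big)^{1/2}\Big(\sum_u\omega_jW_1^{2r}\Big)^{1/2}\lesssim1.
\]
This proves the lemma for the new stage, with exponent $c/2$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:weyl}]
Apply lemma \ref{lem:stages} to the stage $(0,\partial[\ell])$, with $z=0$, $g_{\emptyset,b}=f_b$ and $h=\alpha\cdot f_\ell+\xi\cdot x$. Here $W$ is a constant, and $W\lesssim1$ when $c_0$ is small in terms of $d$. The widths are comparable to $P$ and at most $2P$, so positivity gives $\Pi_{\partial[\ell]}(\alpha\cdot M_{[\ell]})\ll\Pi_\ell(\alpha;2P)$. The proposition follows.
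\end{proof}

\end{document}
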